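# The dam-break problem for the multidimensional shallow water and isentropic Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** A body of water with a vertical face is released on a dry bed. For a straight face and constant data, the flow is Ritter's explicit rarefaction wave of 1892. We solve the problem for a face of any smooth shape, for large rotational data of finite regularity, and over any smooth topography. The result holds in every dimension for the isentropic Euler equations with $1<\gamma<3$, where it describes the expansion of a gas into vacuum. The solution is Lipschitz for positive times, its shoreline moves like a family of free particles, and it is the only weak solution satisfying the energy inequality. For two-dimensional shallow water and for a three-dimensional monatomic gas, sufficiently expanding data give global solutions. For $\gamma>3$ the existence of Lipschitz solutions fails. The proof uses variables in which Ritter's wave is constant and the shoreline lies at infinity.

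## 1. Introduction

### 1.1. Presentation of the problem

We consider, for $x\in\mathbb R^d$,

$$
\begin{cases}\partial_tH+\operatorname{div}(HU)=0,\\ \partial_t(HU)+\operatorname{div}(HU\otimes U)+\nabla p(H)=-H\nabla B,\end{cases}\qquad p(H)=\frac{H^\gamma}{\gamma}.\tag{1.1}
$$

For $d=2$ and $\gamma=2$ these are the shallow water equations for the depth $H$ and the velocity $U$ over a bottom $B$. For other $\gamma$ they describe an isentropic gas in a potential $B$.

The theory of a moving shoreline depends on the way $H$ vanishes. Lannes and Métivier [LM] treated the one-dimensional shallow water and Green-Naghdi equations when $H$ vanishes linearly. For (1.1) this is the physical vacuum regime, which is well posed in several dimensions [CS, JM, IT]. When $H^{(\gamma-1)/2}$ is smooth across the shoreline, solutions are given by [MUK]; see [JLM] for gradient blow-up at a stationary vacuum boundary.

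Neither theory covers the dam-break problem, in which the initial depth jumps to zero:

$$
(H,HU)_{|t=0}=(H_0,H_0U_0)\,\mathbf 1_\Omega,\qquad \inf_\Omega H_0>0.\tag{1.2}
$$

For $\gamma=2$, $B=0$, $\Omega=\{x_1<0\}$, $H_0=1$ and $U_0=0$, Ritter [Ri] found the centered rarefaction wave

$$
H=\Big(\frac{2t-x_1}{3t}\Big)^2,\qquad U_1=\frac23\Big(1+\frac{x_1}t\Big),\qquad -t<x_1<2t .
$$

It is the basic model of a flood front and, after a change of frame, of the swash that follows a bore on a beach [SM, PW]. For recent explicit solutions with topography, see [SSIH]. In gas dynamics, (1.2) is the vacuum case of the Riemann problem across a curved surface.

In several dimensions, shock fronts were constructed by Majda [Ma1], and centered rarefaction waves by Alinhac [Al] with a Nash-Moser scheme. Luo and Yu [LY] obtained estimates without loss of derivatives for two-dimensional irrotational perturbations of a plane rarefaction. These works require the density to be bounded from below in the wave.

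With vacuum, Greenspan and Butler [GB] found the law of the front for symmetric flows. The closest earlier work is that of Bautin and Deryabin [BD], who construct the flow by power series for analytic data, also for $1<\gamma<3$. Self-similar expansions of a wedge are studied in [LZ], and the uniqueness of plane rarefactions in [CC, FK]. To our knowledge, there was no existence theorem for (1.1)–(1.2) in dimension $d\ge2$ without analyticity or symmetry.

Three singularities meet at the initial boundary. The gradient has size $1/t$. It jumps across a characteristic surface, the *head* of the wave. At the shoreline, all the characteristic speeds coincide.

We handle the first and the third with one change of variables. Let $s\in(0,1]$ be the distance to the shoreline divided by the width of the wave. We divide the unknown by $s$ and use $\log s$ as a coordinate. Ritter's wave then becomes constant, and (1.1) becomes a symmetric hyperbolic system with bounded coefficients and time derivative $t\partial_t$. Its energy estimate allows a growth $t^{1-\nu}$ with $\nu>0$ when $\gamma<3$. Curvature, vorticity and topography produce errors of size $t$, so the estimate closes.

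Here is a qualitative form of the result. The precise statements are Theorems 4.1 and 4.2.

**Theorem.** *Let $1<\gamma<3$, let $\Omega\subset\mathbb R^d$ be bounded with smooth boundary $\Gamma$ and outer normal $n$, and let $(H_0,U_0)$ have enough derivatives on $\overline\Omega$. Then (1.1)–(1.2) has a solution on a time interval that depends only on bounds for the data. The solution is Lipschitz for $t>0$ and is the only weak solution satisfying the energy inequality. Its shoreline is $\{X(t,y):y\in\Gamma\}$, where*

$$
\ddot X=-\nabla B(X),\qquad X(0,y)=y,\qquad \dot X(0,y)=U_0(y)+\tfrac2{\gamma-1}H_0(y)^{\frac{\gamma-1}2}n(y).
$$

No smallness, convexity or irrotationality is assumed. Unlike [LY], we lose a finite number of derivatives between the data and the solution. We do not treat the Green-Naghdi equations or the borderline value $\gamma=3$.

Several tools are borrowed. The symmetric variables come from [MUK], and the treatment of equations in $t\partial_t$ follows Fuchsian reduction [Ki]. We reduce a characteristic problem to a Cauchy problem as Rendall does [Re]. Uniqueness uses the relative energy [Da] with the one-sided bound familiar from [CC, FK]. Global solutions come from Serre's projective transformation [Se].

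### 1.2. Outline of the paper

Section 2 locates the two edges of the wave and writes the equations between them. Section 3 studies the linearization at Ritter's profile. Section 4 states the results and reduces existence to two propositions, which are proved in Sections 5 and 6. Uniqueness is proved in Section 7. Global solutions and the case $\gamma>3$ are treated in Section 8.

## 2. Reformulation of the problem

### 2.1. The symmetric form

Set

$$
\theta=\frac{\gamma-1}2,\qquad S=\frac{H^\theta}\theta,\qquad V=(S,U),\qquad D_t=\partial_t+U\cdot\nabla,\qquad \mathbf J(\xi)=\begin{pmatrix}0&\xi^T\\ \xi&0\end{pmatrix}.
$$

Where $H>0$, (1.1) is equivalent to

$$
D_tV+\theta S\,\mathbf J(\nabla)V=(0,-\nabla B).\tag{2.1}
$$

We solve (2.1) in the whole space, including the dry region, where it reads $D_tU=-\nabla B$. For $\theta<1$, the chain rule shows that a Lipschitz solution with $S\ge0$ satisfies (1.1) and the local conservation of energy.

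**Assumption 2.1.** *We have $1<\gamma<3$. The open set $\Omega$ is bounded, with smooth boundary $\Gamma$. The function $B$ is smooth and bounded with all its derivatives. The data satisfy $\|(S_0,U_0)\|_{C^K(\overline\Omega)}\le M$ and $S_0\ge1/M$.*

**N.B.** We fix an integer $m>d/2+1$. Constants may depend on $m,M,\gamma,\Omega,B$. A function is called *regular* if it is bounded in $C^k$ by such a constant, where $k$ can be made as large as needed by increasing $K$. The proof has finitely many steps, each losing finitely many derivatives, and this fixes $K=K(m,d)$. The time $T$ is decreased finitely many times.

We use the classical theory of quasilinear symmetric hyperbolic systems on $\mathbb R^d$, $\Gamma$ and $\mathbb R\times\Gamma$ [Ka, Ma2, Ta]. If $k>\frac12\dim+1$, the coefficients have $k$ bounded derivatives, and the data and source are in $H^k$, then there is a unique local solution in $C(H^k)$. It satisfies the $H^k$ energy inequality and can be continued as long as its Lipschitz norm is bounded.

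### 2.2. The two edges of the wave

*The shoreline.* Extend $U_0+S_0n$ from $\Gamma$ to a compactly supported regular field $U_0^\sharp$, and solve

$$
\ddot X=-\nabla B(X),\qquad X(0,x)=x,\qquad \dot X(0,x)=U_0^\sharp(x).
$$

For small $t$, the map $X(t,\cdot)$ is a diffeomorphism of $\mathbb R^d$. The field $U^\sharp=\dot X\circ X^{-1}$ is regular, and $(0,U^\sharp)$ solves (2.1). Put $\Omega_t=X(t,\Omega)$ and $\Gamma_t=X(t,\Gamma)$. For $y\in\Gamma$, let $N(t,y)$ be the outer unit normal to $\Gamma_t$ at $X(t,y)$.

Near $\Gamma_t$ we use the tubular coordinates $x=X(t,y)-rN(t,y)$. From now on $X,\dot X,N$ are evaluated at $(t,y)$. As functions of $(t,x)$, the coordinates satisfy

$$
\nabla r=-N,\qquad \partial_tr=\dot X\cdot N,\qquad (\partial_t+\dot X\cdot\nabla)y=0\ \text{ on }\{r=0\}.\tag{2.2}
$$

*The head.* Extend $(S_0,U_0)$ to a compactly supported regular function, and cut off $\nabla B$ far from $\Omega$. The classical theory gives a regular solution $V^\flat=(S^\flat,U^\flat)$ of (2.1) near $[0,T]\times\overline\Omega$, with $S^\flat>0$ there. Near $\Gamma$, solve the eikonal equation

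$$
\partial_t\phi+U^\flat\cdot\nabla\phi=\theta S^\flat|\nabla\phi|,\tag{2.3}
$$

where $\phi(0,\cdot)$ is the signed distance to $\Gamma$, positive outside $\Omega$. The head is the surface $\{\phi=0\}$.

At $t=0$, the head has normal velocity $U_0\cdot n-\theta S_0$ and the shoreline has normal velocity $U_0\cdot n+S_0$. By the implicit function theorem, the head is therefore a graph

$$
r=t\,b(t,y),\qquad b\text{ regular},\qquad b(0,\cdot)=b_0:=(1+\theta)S_0>0 .
$$

We call $\{0<r<tb\}$ the *fan*, and the rest of $\Omega_t$ the *core*. The solution will be $V^\flat$ in the core and $(0,U^\sharp)$ outside $\Omega_t$.

### 2.3. The equations in the fan

In the fan we set

$$
s=\frac r{tb},\qquad \ell=\log s\in(-\infty,0),\qquad V=(0,\dot X)+s\,W(t,\ell,y),\qquad W=(\sigma,w).\tag{2.4}
$$

Let $y_1,\dots,y_d$ be the coordinates of $y\in\Gamma\subset\mathbb R^d$, and let $\partial_1,\dots,\partial_d$ be the components of the tangential gradient on $\Gamma$.

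**Lemma 2.2.** *Under (2.4), equation (2.1) is equivalent to*

$$
\mathcal F(W):=t\partial_tW+\mathbf A\,(\partial_\ell W+W)+ts\sum_{j=1}^d\mathbf A_j\partial_jW+tG=0.\tag{2.5}
$$

*The matrices $\mathbf A,\mathbf A_j$ are symmetric. Together with $G$, they are affine in $W$, with coefficients regular in $(t,y,s)\in[0,T]\times\Gamma\times[0,2]$. Moreover $\mathbf A=\mathbf A_*+t\mathbf A'$, where $\mathbf A'$ is of the same type and*

$$
\mathbf A_*(y,W)=-\Big(1+\frac{w\cdot n}{b_0}\Big)I-\frac{\theta\sigma}{b_0}\mathbf J(n).\tag{2.6}
$$

*Proof.* Insert (2.4) into (2.1), multiply by $t/s$, and use $\ddot X=-\nabla B(X)$. The chain rule gives (2.5) with

$$
\mathbf A=t(D_t\ell)I+t\theta S\,\mathbf J(\nabla\ell),\qquad \mathbf A_j=\frac{D_ty_j}{s}I+\theta\sigma\mathbf J(\nabla y_j),\tag{2.7}
$$

$$
G=\Big(\theta\sigma\operatorname{div}\dot X,\ \sum_j\frac{D_ty_j}s\partial_j\dot X+\frac{\nabla B(x)-\nabla B(X)}s\Big).
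$$

By (2.2), $D_ty=(\partial_t+\dot X\cdot\nabla)y+s\,w\cdot\nabla y$, and the first term is $r=tbs$ times a regular function. Hence $D_ty/s$ has regular coefficients. The last quotient in $G$ is regular because $x-X=-tbsN$.

Finally, $D_tr=-s\,w\cdot N$ and $\ell=\log r-\log t-\log b$, so

$$
tD_t\ell=-1-\frac{w\cdot N}b-t\frac{D_tb}b,\qquad ts\nabla\ell=-\frac Nb-ts\frac{\nabla b}b.\tag{2.8}
$$

Since $S=s\sigma$, this proves the remaining assertions. ∎

Set $e_\pm=(1,\pm n)$, so that $\mathbf J(n)e_\pm=\pm e_\pm$. Ritter's wave corresponds to

$$
W_0(y)=S_0(y)\,e_- ,
$$

which does not depend on $\ell$. With $\kappa=\theta/(1+\theta)$ we have

$$
\mathbf A^0:=\mathbf A_*(y,W_0)=-\kappa\big(I+\mathbf J(n)\big),\qquad \mathbf A^0W_0=0.\tag{2.9}
$$

Let $W^\flat$ be obtained from $V^\flat$ by (2.4). It is a regular solution of (2.5) near $\ell=0$. Its trace $g=W^\flat_{|\ell=0}$ satisfies $g(0,\cdot)=W_0$. We must solve (2.5) for $\ell<0$ with $W=g$ on $\{\ell=0\}$.

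**Lemma 2.3.** *The matrix $\mathbf A^\flat=\mathbf A(t,y,1,g)$ is nonpositive. Its kernel is spanned by a regular unit vector $e(t,y)$ with $e(0,\cdot)=e_-/\sqrt2$, and it has a regular inverse on $e^\perp$. If $W=g$ on $\{\ell=0\}$, then $e\cdot\mathcal F(W)=0$ there.*

*Proof.* On the head, $\ell$ and $\phi$ vanish and increase in opposite directions. Thus (2.3) gives $D_t\ell=-\theta S|\nabla\ell|$ for the state $V^\flat$. By (2.7),

$$
\mathbf A^\flat=-|\xi|I+\mathbf J(\xi),\qquad \xi=t\theta S\nabla\ell .
$$

By (2.8), $\xi$ is regular and equals $-\kappa n$ at $t=0$. The eigenvalues of $\mathbf A^\flat$ are $0$, $-|\xi|$ and $-2|\xi|$. The first is simple, with $e=(1,\xi/|\xi|)/\sqrt2$.

Since $\mathbf A^\flat e=0$, the trace of $e\cdot\mathcal F(W)$ does not involve $\partial_\ell W$. It is therefore equal to the trace of $e\cdot\mathcal F(W^\flat)=0$. ∎

## 3. Linearization at Ritter's profile

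Drop from (2.5) the terms that carry a factor $t$, except $t\partial_t$, and linearize at $W_0$. By (2.6) and (2.9), we obtain the operator $t\partial_t+\mathbf A^0\partial_\ell+\mathbf C^0$, where

$$
\mathbf C^0Z=\mathbf A^0Z+\frac{\theta\zeta-z\cdot n}{1+\theta}\,e_-,\qquad Z=(\zeta,z).\tag{3.1}
$$

**Lemma 3.1.** *Let $q=\frac{1-\theta}{1+\theta}=\frac{3-\gamma}{\gamma+1}\in(0,1)$. Then $\mathbf C^0e_-=e_-$ and*

$$
Z\cdot\mathbf C^0Z\ge-\Big(1-\frac q2\Big)|Z|^2 .
$$

*Proof.* Write $Z=Z_+e_++Z_-e_-+Z_\tau$ with $Z_\tau\perp e_\pm$. Then $|Z|^2=2Z_+^2+2Z_-^2+|Z_\tau|^2$, and (3.1) becomes

$$
\mathbf C^0Z=-2\kappa Z_+e_+-\kappa Z_\tau+(Z_--qZ_+)e_- .
$$

Since $1-2\kappa=q$ and $\kappa<1/2$,

$$
\begin{aligned}
Z\cdot(I+\mathbf C^0)Z&=2qZ_+^2-2qZ_+Z_-+4Z_-^2+(1-\kappa)|Z_\tau|^2\\
&\ge qZ_+^2+(4-q)Z_-^2+\tfrac12|Z_\tau|^2\ \ge\ \tfrac q2|Z|^2 .\qquad∎
\end{aligned}
$$

**Remark 3.2.** The linearized equation has solutions with $Z_+=t\,s^{q/(2\kappa)}$. They are bounded at the shoreline only if $\gamma\le3$. For $\gamma=2$ they contribute $t\,s^{3/2}$ to $V$. This is why we measure regularity with $\partial_\ell=s\partial_s$ rather than $\partial_s$.

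## 4. Main result

### 4.1. Notations

Let $\mathcal A^m$ be the space of sums $W=W_\infty(y)+W'(\ell,y)$ with $W_\infty\in H^m(\Gamma)$ and $W'\in H^m((-\infty,0)\times\Gamma)$, endowed with the sum of the two norms. It embeds in $C^1_b$, and $W'$ and its first derivatives tend to $0$ as $\ell\to-\infty$.

We write $f\in\mathcal O$ if $f$ and its derivatives with respect to $t\partial_t$, $\partial_\ell$, $\partial_j$ are continuous for $t>0$ and $O(t)$, up to an order that is as large as needed. This class is stable under products and under multiplication by regular functions. It contains the regular functions that vanish at $t=0$.

Set $P=p/(\gamma-1)$. An *admissible weak solution* of (1.1) on $[0,T]$ is a pair $(\rho,v)$ with $\rho\ge0$ and $\sup_t\int(\rho+\rho|v|^2+\rho^\gamma)<\infty$ that has the following two properties. First, for all $t$ and all bounded Lipschitz $\varphi,\psi$,

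$$
\Big[\int\rho\varphi\Big]_0^t=\int_0^t\!\!\int\rho(\partial_t\varphi+v\cdot\nabla\varphi),
$$

$$
\Big[\int\rho v\cdot\psi\Big]_0^t=\int_0^t\!\!\int\rho v\cdot(\partial_t\psi+v\cdot\nabla\psi)+p(\rho)\operatorname{div}\psi-\rho\nabla B\cdot\psi .
$$

Second, the energy $E(t)=\int\frac12\rho|v|^2+P(\rho)+\rho B$ satisfies $E(t)\le E(0)$ for almost every $t$.

By truncation and mollification, the two identities hold for any weakly continuous distributional solution with these bounds.

### 4.2. Statement of the results

**Theorem 4.1.** *Let $m>d/2+1$. There is $K=K(m,d)$ such that, under Assumption 2.1, there are $T,C>0$, depending on the data only through $M$, and a solution $V$ of (2.1) on $[0,T]\times\mathbb R^d$ with the following properties.*

**i.** *$V$ is bounded, and locally Lipschitz away from $\{0\}\times\Gamma$. The corresponding pair $(H,U)$ is an admissible weak solution of (1.1)–(1.2) with constant energy, and $\{H(t,\cdot)>0\}=\Omega_t$.*

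**ii.** *$V=V^\flat$ in the core and $V=(0,U^\sharp)$ outside $\Omega_t$. In the fan, $V$ is given by (2.4), with $\|W(t)-W_0\|_{\mathcal A^m}\le Ct$.*

**iii.** *For $t>0$, $V$ is $C^1$ in the fan up to both edges. Uniformly in the fan,*

$$
H=\Big(\frac{\theta r}{(1+\theta)t}\Big)^{1/\theta}\big(1+O(t)\big),\qquad \nabla U=\frac{N\otimes N}{(1+\theta)t}+O(1).\tag{4.1}
$$

**iv.** *If the data are $C^\infty$, then $W(t)\in\mathcal A^{k}$ for all $k$ and all $t\in(0,T]$.*

For shallow water, (4.1) reads $H=(r/3t)^2(1+O(t))$. The vorticity is bounded, although the gradient is not.

For any admissible weak solution $(\rho,v)$, define

$$
\mathcal E(t)=\int\tfrac12\rho|v-U|^2+P(\rho)-P(H)-P'(H)(\rho-H).
$$

When $\gamma=2$, the last three terms add up to $\frac12(\rho-H)^2$.

**Theorem 4.2.** *Let $(H,U)$ be given by Theorem 4.1. Every admissible weak solution, whatever its data, satisfies $\mathcal E(t)\le e^{Ct}\mathcal E(0)$ for almost every $t\in[0,T]$. In particular, $(H,HU)$ is the only admissible weak solution with data (1.2).*

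Uniqueness is not automatic for discontinuous data: it fails for some Riemann data without vacuum [CDK]. The estimate also shows that admissible solutions converge to $(H,HU)$ when the vertical face is approximated by steep slopes, or the dry bed by a film whose mass and energy tend to zero.

**Corollary 4.3.** *Let $B=0$, $d\ge2$ and $\gamma=1+2/d$, and let $T$ be given by Theorem 4.1. For every $\Lambda\ge1/T$, the data $(H_0,U_0+\Lambda x)$ in $\Omega$ have a unique admissible weak solution for all $t\ge0$. It is locally Lipschitz for $t>0$, and its shoreline is $\{y+t(U_0+\Lambda y+S_0n):y\in\Gamma\}$.*

This covers shallow water in dimension two and monatomic gases in dimension three.

**Proposition 4.4.** *Let $\gamma>3$, $d=1$, $B=0$, $\Omega=(-1,0)$, $S_0=1$ and $U_0=-x$. For no $T>0$ does (1.1)–(1.2) have a weak solution such that $S$ is compactly supported and $V$ is bounded and locally Lipschitz away from $\{0\}\times\Gamma$.*

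### 4.3. A singular Cauchy problem

Let $\Sigma$ be $\Gamma$ or $\mathbb R\times\Gamma$. Put $\partial_0=\partial_\ell$; this derivative is absent when $\Sigma=\Gamma$. Consider

$$
t\partial_tR+\sum_{i=0}^d\mathbf B_i\,\partial_iR+\mathbf C\,R=f\qquad\text{on }(0,T]\times\Sigma.\tag{4.2}
$$

**Proposition 4.5.** *Let $k>\frac12\dim\Sigma+1$ and $\nu\in(0,1)$. Assume that:*

- **(a)** *the $\mathbf B_i$ are symmetric, and $\mathbf B_i,\mathbf C$ are affine in $R$, with coefficients continuous and bounded in $t$ with values in $C_b^k(\Sigma)$;*
- **(b)** *at $R=0$, in $C_b^k$, one has $\mathbf B_0=\mathbf B^0(y)+O(t)$, $\mathbf B_j=O(t)$ for $j\ge1$, and $\mathbf C=\mathbf C^0(y)+O(t)$;*
- **(c)** *$Z\cdot\mathbf C^0Z\ge-(1-\nu)|Z|^2$ for all $Z$;*
- **(d)** *$f\in C((0,T];H^k)$ and $\|f(t)\|_{H^k}=O(t)$.*

*After decreasing $T$, (4.2) has a unique solution $R\in C((0,T];H^k)$ with $\|R(t)\|_{H^k}=O(t)$. The time and the bound depend only on the constants in the hypotheses.*

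*Suppose in addition that $\Sigma=\mathbb R\times\Gamma$, that $f=0$ for $\ell>0$, and that $\mathbf B_0\le0$ at $R=0$, $\ell=0$. Then $R=0$ for $\ell\ge0$.*

### 4.4. The approximate solution

We extend $\mathcal F$ to $\ell>0$ by replacing $s$ with a smooth function of $\ell$ that equals $e^\ell$ for $\ell\le0$, takes values in $(0,2]$, and is constant for large $\ell$. Fix $\chi\in C_c^\infty(-1,1)$ equal to $1$ near $0$.

**Proposition 4.6.** *There are functions $W_\infty(t,y)$ and $Z_1(t,y),\dots,Z_m(t,y)$, with $W_\infty-W_0\in\mathcal O$ and $Z_j\in\mathcal O$, such that*

$$
W^a=W_\infty+\chi(\ell)\Big(g-W_\infty+\sum_{j=1}^m\ell^jZ_j\Big)
$$

*has the following property: $f:=-\mathbf 1_{\{\ell<0\}}\mathcal F(W^a)$ belongs to $C((0,T];H^m(\mathbb R\times\Gamma))$ and is $O(t)$ in this norm.*

### 4.5. Proof of Theorem 4.1, points i–iii

We solve

$$
\mathcal F(W^a+R)-\mathcal F(W^a)=f\qquad\text{on }(0,T]\times\mathbb R\times\Gamma.\tag{4.3}
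$$

By Lemma 2.2, this equation has the form (4.2), with $\mathbf B_0=\mathbf A(W^a+R)$ and $\mathbf B_j=ts\mathbf A_j(W^a+R)$. Since $W^a-W_0\in\mathcal O$, hypotheses (a) and (b) hold with $\mathbf B^0=\mathbf A^0$ and $\mathbf C^0$ given by (3.1). Lemma 3.1 gives (c) with $\nu=q/2$, and Proposition 4.6 gives (d). At $R=0$ and $\ell=0$ we have $\mathbf B_0=\mathbf A^\flat\le0$.

Proposition 4.5 therefore provides a solution $R$ that is $O(t)$ in $H^m$ and vanishes for $\ell\ge0$. Hence $W=W^a+R$ solves (2.5) for $\ell<0$, equals $g$ on $\{\ell=0\}$, and satisfies the bound in point ii. In particular $\sigma=S_0+O(t)>0$.

Define $V$ as in point ii. It is continuous across the head because $W=g$ there. It is continuous across the shoreline because $sW\to0$ and $U^\sharp=\dot X$ on $\Gamma_t$. In the fan,

$$
\nabla V=\nabla(0,\dot X)+(s\nabla\ell)\otimes(\partial_\ell W+W)+s\sum_j\nabla y_j\otimes\partial_jW .
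$$

By (2.8) and the definition of $\mathcal A^m$, this expression extends continuously to both edges. So does $\partial_tV$, by the equation.

We have $s\nabla\ell=-N/(tb_0)+O(1)$ and $\partial_\ell W+W=S_0(1,-N)+O(t)$. This gives the second formula in (4.1). The first follows from $S=r\sigma/(tb)$.

Thus $V$ is a Lipschitz solution of (2.1) on $[\delta,T]\times\mathbb R^d$ for every $\delta>0$. It is bounded, and the fan has width $O(t)$. Letting $\delta\to0$ in the weak formulation and in the energy identity proves point i. ∎

Point iv is proved in §6.3.

## 5. The singular Cauchy problem

We prove Proposition 4.5.

**Step 1. Energy estimate.** For $0<\eta\le1$, set

$$
\|R\|_\eta^2=\sum_{a+|\beta|\le k}\eta^{2|\beta|}\|\partial_\ell^a\partial^\beta R\|_{L^2}^2,
$$

where $\partial^\beta$ runs over the products of $|\beta|$ fields $\partial_j$. Apply $\partial_\ell^a\partial^\beta$ to (4.2) and take the scalar product with $\eta^{2|\beta|}\partial_\ell^a\partial^\beta R$. The contributions to $\frac t2\frac d{dt}\|R\|_\eta^2$ are the following.

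- The operator $\mathbf B^0\partial_\ell$ is skew-adjoint, because $\mathbf B^0$ is symmetric and independent of $\ell$. It contributes $0$.
- By (c), the matrix $\mathbf C^0$ contributes at most $(1-\nu)\|R\|_\eta^2$.
- The commutator of $\partial_\ell^a\partial^\beta$ with $\mathbf B^0\partial_\ell+\mathbf C^0$ has order at most $k$ and contains fewer than $|\beta|$ tangential derivatives. These commutators contribute at most $C_1\eta\|R\|^2_\eta$, with $C_1$ independent of $\eta$. We fix $\eta$ so that $C_1\eta\le\nu/4$.
- The remaining operator has a symmetric principal part. Each of its coefficients is the sum of a term that is $O(t)$ in $C^k_b$ and a term that is $O(\|R\|_\eta)$ in $H^k$. Integration by parts and the usual commutator estimate bound its contribution by $C_2(t+\|R\|_\eta)\|R\|_\eta^2$.

Consequently, as long as $C_2(t+\|R\|_\eta)\le\nu/4$,

$$
t\frac d{dt}\|R\|_\eta\le\Big(1-\frac\nu2\Big)\|R\|_\eta+C_3t.\tag{5.1}
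$$

**Step 2. Existence.** For $\delta>0$, let $R^\delta$ be the solution on $t\ge\delta$ with $R^\delta(\delta)=0$. By (5.1),

$$
\|R^\delta(t)\|_\eta\le C_3\int_\delta^t(t/t')^{1-\nu/2}dt'\le\frac{2C_3}\nu\,t .
$$

Choose $T$ so that $C_2(1+2C_3/\nu)T<\nu/4$. By continuity, $R^\delta$ exists on $[\delta,T]$ and satisfies this bound.

Away from $t=0$, the derivative $\partial_tR^\delta$ is bounded in $H^{k-1}$. A subsequence therefore converges locally uniformly, together with its first space derivatives, to a solution $R$ with the same bound. The classical theory, applied from positive times, shows that $R$ is continuous in $H^k$.

**Step 3. Uniqueness.** Let $D$ be the difference of two solutions that are $O(t)$ in $H^k$. Their gradients are $O(t)$ in $L^\infty$, so the $L^2$ estimate gives

$$
t\frac d{dt}\|D\|_{L^2}\le(1-\nu+Ct)\|D\|_{L^2}.
$$

Thus $t^{\nu-1}e^{-Ct}\|D\|_{L^2}$ is nonincreasing. It tends to $0$ as $t\to0$, so $D=0$.

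**Step 4. Support.** We freeze the matrices $\mathbf B_i$ at $R=0$. The error this creates in (4.2) is $O(|R||\nabla R|)=O(t|R|)$. Multiplying by $R$ and integrating over $\{\ell>0\}$ gives

$$
\frac t2\frac d{dt}\int_{\ell>0}|R|^2\le(1-\nu+Ct)\int_{\ell>0}|R|^2+\frac12\int_{\ell=0}R\cdot(\mathbf B_0)_{|R=0}\,R .
$$

The last term is nonpositive, and we conclude as in Step 3. ∎

## 6. The approximate solution

We prove Proposition 4.6, and then point iv of Theorem 4.1. We repeatedly use the following consequence of (2.9): if $W-W_0\in\mathcal O$, then $\mathcal F(W)\in\mathcal O$. Also, a solution of (4.2) on $\Gamma$ with large $k$ belongs to $\mathcal O$ in the cases below, because the equation expresses its $t\partial_t$ derivatives through tangential ones.

### 6.1. At the shoreline

Setting $s=0$ and dropping $\partial_\ell W$ in (2.5) gives

$$
t\partial_tW_\infty+\mathbf A(t,y,0,W_\infty)W_\infty+tG(t,y,0,W_\infty)=0.\tag{6.1}
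$$

This is an equation of type (4.2) on $\Gamma$ for $W_\infty-W_0$. Its source is $O(t)$, and $\mathbf C^0$ is given by (3.1). Lemma 3.1 and Proposition 4.5 provide a solution with $W_\infty-W_0\in\mathcal O$.

In (2.5), every coefficient that depends on $s$ does so through a term carrying a factor $t$. Subtracting (6.1), we find that for $\ell\le0$ and derivatives of order at most $m$,

$$
|\partial_\ell^a\partial^\beta\mathcal F(W_\infty)|\le C\,t\,e^\ell.\tag{6.2}
$$

### 6.2. At the head

We construct $Z_1,\dots,Z_m\in\mathcal O$ by induction so that $W^{(j)}=g+\sum_{i=1}^j\ell^iZ_i$ satisfies

$$
\mathcal F(W^{(j)})=\ell^jF_j+O(\ell^{j+1}),\qquad e\cdot F_j=0.\tag{6.3}
$$

For $j=0$ this is Lemma 2.3. Assume (6.3) for some $j<m$, and note that $F_j\in\mathcal O$.

*The component orthogonal to $e$.* Adding $\ell^{j+1}Z$ to $W^{(j)}$ changes the coefficient of $\ell^j$ by $(j+1)\mathbf A^\flat Z$ and leaves the lower coefficients unchanged. Since $F_j\in e^\perp$, we may take

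$$
Z^\perp=-\frac1{j+1}(\mathbf A^\flat)^{-1}F_j\in\mathcal O .
$$

Then $\widetilde W=W^{(j)}+\ell^{j+1}Z^\perp$ satisfies $\mathcal F(\widetilde W)=\ell^{j+1}\widetilde F+O(\ell^{j+2})$, with $\widetilde F\in\mathcal O$.

*The component along $e$.* We now add $\ell^{j+1}\psi e$, with $\psi$ scalar. The coefficient of $\ell^j$ remains zero because $\mathbf A^\flat e=0$. Denote by $\mathbf A[\cdot]$ the linear part of the affine map $W\mapsto\mathbf A$. The $e$-component of the coefficient of $\ell^{j+1}$ vanishes if and only if

$$
t\partial_t\psi+t\sum_i(e\cdot\mathbf A_ie)\,\partial_i\psi+c\,\psi+\delta_{j0}\,(e\cdot\mathbf A[e]e)\,\psi^2=-e\cdot\widetilde F.\tag{6.4}
$$

Here all coefficients are evaluated at $\ell=0$, and

$$
c=e\cdot\mathbf A[e](\partial_\ell\widetilde W+\widetilde W)+(j+1)\,e\cdot\partial_\ell\big(\mathbf A(\widetilde W)\big)e\quad\text{modulo }\mathcal O .
$$

The second term is in $\mathcal O$, because $\mathbf A(\widetilde W)-\mathbf A^0\in\mathcal O$ and $\mathbf A^0$ does not depend on $\ell$. Modulo $\mathcal O$, the first term equals

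$$
\tfrac12\,e_-\cdot(\mathbf C^0-\mathbf A^0)e_-=1,
$$

by Lemma 3.1. Hence $c-1\in\mathcal O$. Proposition 4.5 applies to the scalar equation (6.4) and gives $\psi\in\mathcal O$. With $Z_{j+1}=Z^\perp+\psi e$, (6.3) holds at rank $j+1$.

*Conclusion.* Near $\ell=0$ we have $W^a=W^{(m)}$. Thus $\mathcal F(W^a)$ and its first $m-1$ derivatives in $\ell$ vanish on $\{\ell=0\}$, and extension by zero preserves its $H^m$ regularity. Its norm on $\{-1<\ell<0\}$ is $O(t)$, since $\mathcal F(W^a)\in\mathcal O$. On $\{\ell<-1\}$ we have $W^a=W_\infty$, and (6.2) applies. This proves Proposition 4.6. ∎

### 6.3. Smooth data

Suppose that the data are $C^\infty$, choose smooth extensions in §2.2, and let $k>m$.

Proposition 4.5 with higher indices solves (6.1) and (6.4) with higher regularity on a shorter interval. By uniqueness, these solutions agree with those already constructed. The continuation principle then carries their regularity up to time $T$. The additional coefficients $Z_{m+1},\dots,Z_k$ extend to $(0,T]$, because (6.4) is linear for $j\ge1$.

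Let $W^{a,k}$ be the resulting approximate solution. The function

$$
R^k=R-\mathbf 1_{\{\ell<0\}}\,\chi\sum_{j=m+1}^k\ell^jZ_j
$$

is $O(t)$ in $H^m$ and solves the equation (4.3) associated with $W^{a,k}$. By uniqueness, it agrees for small $t$ with the $H^k$ solution of that equation. Its Lipschitz norm is bounded, so it remains in $H^k$ up to time $T$. Since $W=W^{a,k}+R^k$ for $\ell<0$, point iv follows. ∎

## 7. Uniqueness and stability

We prove Theorem 4.2. By (4.1) and the regularity of $U^\flat$ and $U^\sharp$,

$$
\nabla U+\nabla U^T\ge-CI\qquad\text{a.e. in }(0,T)\times\mathbb R^d.\tag{7.1}
$$

Put $Q=P'(H)=\theta S^2/2$. It is Lipschitz for $t\ge\delta>0$. By (2.1), in the wet and dry regions alike,

$$
D_tU+\nabla Q=-\nabla B,\qquad D_tQ=-p'(H)\operatorname{div}U.\tag{7.2}
$$

Write $\mathcal E=E+\mathcal I$, where

$$
\mathcal I(t)=\int-\rho v\cdot U+\rho\Big(\tfrac12|U|^2-Q-B\Big)+p(H).
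$$

On $[\delta,t]$ we use the test functions $\psi=U$ and $\varphi=\frac12|U|^2-Q-B$. The first two terms of $\mathcal I$ have derivative

$$
\int\rho(U-v)\cdot(\partial_tU+v\cdot\nabla U+\nabla B)-p(\rho)\operatorname{div}U-\rho(\partial_tQ+v\cdot\nabla Q).
$$

The third has derivative $\int(p(H)-Hp'(H))\operatorname{div}U$. Inserting (7.2), we obtain

$$
\mathcal I(t)-\mathcal I(\delta)=-\int_\delta^t\!\!\int\rho\,(v-U)\otimes(v-U):\nabla U+\big(p(\rho)-p(H)-p'(H)(\rho-H)\big)\operatorname{div}U .
$$

Since $p=(\gamma-1)P$ is convex, (7.1) bounds the right-hand side by $C\int_\delta^t\mathcal E$.

We claim that $\mathcal I(\delta)\to\mathcal I(0)$. Cut the test functions with a smooth function that vanishes in an $\varepsilon$-neighborhood of $\Gamma$ and equals $1$ outside the $2\varepsilon$-neighborhood. The cut functions are Lipschitz up to $t=0$, so their contribution converges by the weak formulation. The remainder is bounded by the integral of $C(\rho+\rho|v|)$ over the $2\varepsilon$-neighborhood. This tends to $0$ with $\varepsilon$, uniformly in time, because $\rho$ and $\rho v$ are bounded in $L^\gamma$ and $L^{2\gamma/(\gamma+1)}$. Finally, $\int p(H)$ is continuous in time, and the claim follows.

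Adding the inequality $E(t)\le E(0)$ gives $\mathcal E(t)\le\mathcal E(0)+C\int_0^t\mathcal E$ for almost every $t$, and Gronwall's lemma proves the estimate. For the data (1.2) we have $\mathcal E(0)=0$. The strict convexity of $P$ then gives $\rho=H$ and $\rho v=HU$. ∎

## 8. Global solutions and the restriction on $\gamma$

### 8.1. Proof of Corollary 4.3

Here $\theta d=1$. Let $V$ be given by Theorem 4.1. Following [Se], set $a=1+\Lambda t$ and

$$
S^\Lambda(t,x)=\frac1aS\Big(\frac ta,\frac xa\Big),\qquad U^\Lambda(t,x)=\frac1aU\Big(\frac ta,\frac xa\Big)+\frac{\Lambda x}a .
$$

These functions are defined for all $t\ge0$, because $t/a<1/\Lambda\le T$. On functions of $(t/a,x/a)$, the material derivative along $U^\Lambda$ acts as $a^{-2}D_t$. It follows that the left-hand side of (2.1) for $V^\Lambda$ is

$$
a^{-3}\big(D_tV+\theta S\mathbf J(\nabla)V\big)+a^{-2}\Lambda(\theta d-1)(S,0)=0 .
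$$

The data are $(S_0,U_0+\Lambda x)$ in $\Omega$. The shoreline is $aX(t/a,y)$, which gives the stated formula, and (7.1) is preserved.

To apply Section 7, we need a bounded velocity. Since $B=0$, $V$ vanishes for $|x|\ge R_0$, for some $R_0$. Hence $V^\Lambda=(0,\Lambda x/a)$ for $|x|\ge aR_0$. In that region we replace $U^\Lambda$ by the solution of $D_tU=0$ with data $h(|x|)x/|x|$. Here $h$ is smooth and nondecreasing, $h(r)=\Lambda r$ for $r\le2R_0$, and $h$ is constant for large $r$. This solution is global, bounded and Lipschitz, and it agrees with $\Lambda x/a$ for $|x|\le2aR_0$. Section 7 now applies on every bounded time interval. ∎

### 8.2. Proof of Proposition 4.4

Suppose that such a solution exists. Let $\alpha=U+S$ and $\beta=U-S$. Let $x(t)$ be the characteristic with speed $U+\theta S$ issued from $x_0\in(-1,0)$, and let a prime denote the derivative along it.

The function $\alpha$ is constant along the curve, and $(\log S)'=-\theta\,\partial_x\beta$. In particular, $S$ stays positive on it. The flow is locally bi-Lipschitz. For almost every $x_0$, the derivative $J=\partial x/\partial x_0$ is therefore positive and satisfies $J\partial_x\alpha=-1$ and

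$$
J'=\tfrac12\big((1+\theta)\partial_x\alpha+(1-\theta)\partial_x\beta\big)J=-\frac{1+\theta}2+k(\log S)'J,\qquad k=\frac{\theta-1}{2\theta}>0 .
$$

Integrating gives

$$
0<(S^{-k}J)(T)=1-\frac{1+\theta}2\int_0^TS\big(t,x(t)\big)^{-k}dt.\tag{8.1}
$$

The curve moves to the right relative to the fluid, so the mass on its right is at most $C|x_0|$. For $t\in[T/2,T]$, $S$ is uniformly Lipschitz in $x$, so this mass is at least $c\,S(t,x(t))^{1+1/\theta}$ for some $c>0$. Hence $S(t,x(t))\to0$ uniformly on $[T/2,T]$ as $x_0\to0$. The integral in (8.1) then tends to infinity, which is a contradiction. ∎

## References

[Al] S. Alinhac, Existence d'ondes de raréfaction pour des systèmes quasi-linéaires hyperboliques multidimensionnels, *Comm. Partial Differential Equations* 14 (1989).

[BD] S. P. Bautin and S. L. Deryabin, *Mathematical modelling of the outflow of an ideal gas into vacuum* (in Russian), Nauka, Novosibirsk, 2005.

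[CC] G.-Q. Chen and J. Chen, Stability of rarefaction waves and vacuum states for the multidimensional Euler equations, *J. Hyperbolic Differ. Equ.* 4 (2007).

[CDK] E. Chiodaroli, C. De Lellis and O. Kreml, Global ill-posedness of the isentropic system of gas dynamics, *Comm. Pure Appl. Math.* 68 (2015).

[CS] D. Coutand and S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, *Arch. Ration. Mech. Anal.* 206 (2012).

[Da] C. M. Dafermos, The second law of thermodynamics and stability, *Arch. Ration. Mech. Anal.* 70 (1979).

[FK] E. Feireisl and O. Kreml, Uniqueness of rarefaction waves in multidimensional compressible Euler system, *J. Hyperbolic Differ. Equ.* 12 (2015).

[GB] H. P. Greenspan and D. S. Butler, On the expansion of a gas into vacuum, *J. Fluid Mech.* 13 (1962).

[IT] M. Ifrim and D. Tataru, The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach, *Ann. Inst. H. Poincaré C* 41 (2024).

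[JLM] J. Jang, J. Liu and N. Masmoudi, Gradient blowup of smooth vacuum solutions to 1D compressible Euler equations, arXiv:2605.00407.

[JM] J. Jang and N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, *Comm. Pure Appl. Math.* 68 (2015).

[Ka] T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, *Arch. Ration. Mech. Anal.* 58 (1975).

[Ki] S. Kichenassamy, *Fuchsian Reduction*, Birkhäuser, 2007.

[LM] D. Lannes and G. Métivier, The shoreline problem for the one-dimensional shallow water and Green-Naghdi equations, *J. Éc. polytech. Math.* 5 (2018); arXiv:1710.03651.

[LY] T.-W. Luo and P. Yu, On the stability of multi-dimensional rarefaction waves I, II, *Ann. of Math.* 202 (2025).

[LZ] J. Li and Y. Zheng, Interaction of rarefaction waves of the two-dimensional self-similar Euler equations, *Arch. Ration. Mech. Anal.* 193 (2009).

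[Ma1] A. Majda, The existence of multi-dimensional shock fronts, *Mem. Amer. Math. Soc.* 281 (1983).

[Ma2] A. Majda, *Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables*, Springer, 1984.

[MUK] T. Makino, S. Ukai and S. Kawashima, Sur la solution à support compact de l'équation d'Euler compressible, *Japan J. Appl. Math.* 3 (1986).

[PW] D. H. Peregrine and S. M. Williams, Swash overtopping a truncated plane beach, *J. Fluid Mech.* 440 (2001).

[Re] A. D. Rendall, Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations, *Proc. Roy. Soc. London A* 427 (1990).

[Ri] A. Ritter, Die Fortpflanzung der Wasserwellen, *Z. Vereines Deutscher Ingenieure* 36 (1892).

[Se] D. Serre, Solutions classiques globales des équations d'Euler pour un fluide parfait compressible, *Ann. Inst. Fourier* 47 (1997).

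[SM] M. C. Shen and R. E. Meyer, Climb of a bore on a beach. Part 3. Run-up, *J. Fluid Mech.* 16 (1963).

[SSIH] S. Sharan, P. Sprenger, B. Ilan and M. A. Hoefer, Dry dam-break over parabolic bathymetry, arXiv:2607.13050.

[Ta] M. E. Taylor, *Partial Differential Equations III*, Springer, Chapter 16.
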